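\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Cay}{\operatorname{Cay}}

\begin{document}

\title{Moufang sets with simple root groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct continuum many proper Moufang sets whose root groups are finitely generated, infinite and simple. This disproves the conjecture that proper Moufang sets have nilpotent root groups. The little projective groups are finitely generated and simple as well. The root groups can be chosen to be characteristic quotients of free groups, to have Property (T), or to contain a given countable torsion-free group.
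\end{abstract}

\section{Introduction}

A \emph{Moufang set} is a set $X$ with at least three points, together with \emph{root groups} $U_x < \Sym(X)$, $x \in X$, subject to two conditions: $U_x$ fixes $x$ and is sharply transitive on $X \setminus \{x\}$; and $gU_xg^{-1} = U_{gx}$ for every $g$ in the group $G^\dagger$ generated by the root groups. The doubly transitive group $G^\dagger$ is the \emph{little projective group}. The pointwise stabilizer of two points in $G^\dagger$ is the \emph{Hua subgroup}, and the Moufang set is \emph{proper} if this subgroup is non-trivial. It has been conjectured that the root groups of a proper Moufang set are nilpotent \cite{Seg09}. We show that they need not be.

\begin{theorem}[Corollary \ref{cor:continuum}]
\label{intro:main}
There are continuum many, pairwise non-isomorphic, proper Moufang sets whose root groups are $2$-generated, infinite and simple, and whose little projective groups are finitely generated and simple.
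\end{theorem}

More precise statements are given below (Theorems \ref{intro:general}, \ref{intro:char} and \ref{intro:T}).

\medskip

Tits introduced Moufang sets as the rank one version of Moufang buildings \cite{Tit92}. The basic example is the projective line over a field, with little projective group $\mathrm{PSL}_2$. Irreducible spherical Moufang buildings of higher rank are classified, and all of them are of algebraic origin \cite{TW02}. Finite proper Moufang sets are classified too: they come from $\mathrm{PSL}_2$, $\mathrm{PSU}_3$, and the Suzuki and Ree groups \cite{Shu72,HKS72}. To our knowledge, all the infinite proper examples found so far are also of algebraic origin, and have nilpotent root groups; see \cite{DS09,BDS19}. The \emph{root groups conjecture} (see \cite{Seg09,DS09}) makes three predictions about a proper Moufang set.
\begin{itemize}
\item Its root groups are nilpotent.
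\item If its root groups are abelian, then it is special.
\item If it is special, then its root groups are abelian.
\end{itemize}
We will not need the definition of a special Moufang set. Segev proved the second prediction \cite{Seg09}, and partial results on the third can be found in \cite{DST08}. Theorem \ref{intro:main} refutes the first, together with its weakenings in which ``nilpotent'' is replaced by ``solvable'', ``locally nilpotent'' or ``residually nilpotent''.

\begin{remark}
The Moufang sets that are not proper are the sharply $2$-transitive groups, with the point stabilizers as root groups. These are known to be wild. Rips, Segev and Tent built non-split examples using free products and HNN extensions \cite{RST17} (see also \cite{TZ16}), and Andr\'e and Guirardel built finitely generated simple ones with Property (T) \cite{AG24}. We refer to \cite{Ten26} for a recent account. Tent's sharply $3$-transitive groups \cite{Ten16} do have non-trivial two-point stabilizers, but their point stabilizers have no regular normal subgroup, so they do not define Moufang sets.
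\end{remark}

In a proper Moufang set, the root group is a proper normal subgroup of the point stabilizer. Any relation imposed on it must therefore be invariant under the Hua subgroup, and must not collapse that subgroup. Coulon and Fournier-Facio solved a problem of the same shape in order to construct simple characteristic quotients of free groups \cite{CFF}. Their idea is to run small cancellation in an acylindrically hyperbolic overgroup, with relators taken from the normal subgroup. Applying it to point stabilizers, we obtain the following.

\begin{theorem}[Theorem \ref{thm:general}]
\label{intro:general}
Let $E$ be an acylindrically hyperbolic group that contains an involution and has no non-trivial finite normal subgroup. Let $U \neq \{1\}$ be a finitely generated, torsion-free, normal subgroup of $E$. Then there is a subgroup $N < U$, normal in $E$, such that $U/N$ is infinite, simple, and isomorphic to the root groups of a proper Moufang set.
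\end{theorem}

The proof alternates two operations on a relatively hyperbolic group $G$, acting on the cosets of its peripheral subgroup $B = U \rtimes \mathbb Z/2\mathbb Z$. The first is an HNN extension, modelled on \cite{RST17}, that merges two orbits of pairs of points at the cost of enlarging $B$. The second absorbs the new generators of $B$ into $U$ by the method of \cite{CFF}, and carries the new relations over to $G$ by Dehn filling. The general scheme of alternating HNN extensions with quotients, so as to retain finite generation, comes from \cite{Osi10}, and was used for sharply $2$-transitive groups in \cite{AG24}.

\medskip

Different choices of $E$ lead to different root groups. The automorphism group of the free group $F_n$ gives:

\begin{theorem}[Corollary \ref{cor:char}]
\label{intro:char}
Let $n \geq 2$ and let $L$ be a countable torsion-free group. There is a proper Moufang set whose root groups are simple characteristic quotients of $F_n$ that contain $L$.
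\end{theorem}

\begin{theorem}[Corollary \ref{cor:T}]
\label{intro:T}
There is a proper Moufang set whose root groups and little projective group are infinite simple groups with Property (T).
\end{theorem}

In all these examples the Hua subgroup has order two. The conjecture cannot be rescued by asking for a larger one, as our last result shows. Its proof uses only the first of the two operations, so finite generation and simplicity of the root groups are lost.

\begin{theorem}[Theorem \ref{thm:hua}]
Every countable group without involutions is the Hua subgroup of a Moufang set with non-abelian free root groups.
\end{theorem}

The last section contains two open questions.

\section{Small cancellation theory}

We need two kinds of quotients: small cancellation quotients for the point stabilizer, and Dehn fillings for the whole permutation group. Throughout, HNN extensions are allowed to have finitely many stable letters.

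\subsection{Acylindrically hyperbolic groups}

We follow the terminology of \cite{Osi16}. Call a generating set $A$ of a group $E$ \emph{acylindrical} if the Cayley graph $\Cay(E,A)$ is hyperbolic, and the action of $E$ on it is acylindrical and non-elementary. A group is acylindrically hyperbolic if and only if it has such a generating set \cite[Theorem 1.2]{Osi16}. We write $\mathsf B_A(R)$ for the set of elements of $A$-length at most $R$. A subgroup $W < E$ is \emph{suitable} for $A$ if it acts non-elementarily on $\Cay(E,A)$ and normalizes no non-trivial finite subgroup of $E$.

\begin{lemma}[{\cite[Lemma 2.6]{CFF}}]
\label{lem:subnormal}
Let $A$ be an acylindrical generating set of $E$, and suppose that $E$ has no non-trivial finite normal subgroup. Then all non-trivial subnormal subgroups of $E$ are suitable for $A$.
\end{lemma}

\begin{lemma}
\label{lem:extend}
Let $A$ be an acylindrical generating set of $E$. Suppose that one of the following holds.
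\begin{itemize}
\item $E' = E * L$ for some group $L$, and $A' = A \cup L$.
\item $E'$ is an HNN extension of $E$ over finite subgroups, with set of stable letters $Z$, and $A' = A \cup Z$.
\end{itemize}
Then $A'$ is an acylindrical generating set of $E'$, and every subgroup of $E$ that is suitable for $A$ is suitable for $A'$.
\end{lemma}

\begin{proof}
The group $E'$ is hyperbolic relative to $\{E,L\}$, respectively to $E$. Hence $\Cay(E',A')$ is hyperbolic and the action on it is acylindrical \cite[Theorem 2.7 and Section 5]{ABO19}. A path that leaves $\Cay(E,A)$ through an edge of the Bass--Serre tree must return through the same edge. Its exit and return points then differ by an element of one of finitely many finite subgroups of $E$. So $\Cay(E,A)$ is quasi-isometrically embedded in $\Cay(E',A')$, and non-elementary subgroups of $E$ remain non-elementary.

Let $W < E$ be suitable for $A$, and suppose that it normalizes a finite subgroup $F < E'$. As $W$ is infinite and edge stabilizers are finite, the only vertex of the tree fixed by $W$ is the vertex $v$ with stabilizer $E$. Now $W$ preserves the non-empty subtree fixed by $F$, so it fixes the projection of $v$ to this subtree. Thus $F$ fixes $v$. It follows that $F < E$, and so $F = \{1\}$.
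\end{proof}

\subsection{Small cancellation inside a normal subgroup}

We use Hull's theorem in the following form. The last item comes from its proof; see also \cite[Theorem 2.9]{CFF}.

\begin{theorem}[{\cite[Theorem 7.1]{Hul16}}]
\label{thm:sc}
Let $A$ be an acylindrical generating set of $E$, let $W < E$ be suitable for $A$, let $Y \subset E$ be finite, and let $R \geq 0$. There are an epimorphism $\pi \colon E \to \bar E$ and an acylindrical generating set $\bar A \supset \pi(A)$ of $\bar E$ such that:
\begin{enumerate}
\item $\pi$ is injective on $\mathsf B_A(R)$;
\item $\pi(Y) \subset \pi(W)$, and $\pi(W)$ is suitable for $\bar A$;
\item every element of finite order in $\bar E$ has a preimage of the same order;
\item $\ker \pi$ is the normal closure of a subset of $Y \cdot W$.
\end{enumerate}
\end{theorem}

\begin{definition}
A triple $(E,A,U)$ is \emph{admissible} if $A$ is an acylindrical generating set of $E$, the group $E$ has no non-trivial finite normal subgroup, and $U$ is a non-trivial, finitely generated, torsion-free, normal subgroup of $E$.
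\end{definition}

The next proposition adapts the inductive step of \cite[Theorem 3.5]{CFF}, so that new generators are absorbed into $U$ at the same time.

\begin{proposition}
\label{prop:absorb}
Let $(E,A,U)$ be admissible, and let $q \colon E \to E/U$ be the projection. Let $E'$ be one of the following groups.
\begin{itemize}
\item[(a)] The free product $E * L$, where $L$ is a torsion-free group with a finite generating set $Z$.
\item[(b)] An HNN extension of $E$ over finite subgroups, with a possibly empty set $Z$ of stable letters, whose defining isomorphisms $\varphi$ satisfy $q \circ \varphi = q$.
\end{itemize}
Let $A'$ be as in Lemma \ref{lem:extend}, and extend $q$ to $q' \colon E' \to E/U$ by sending $Z$ to $1$. Then for all $u \in U \setminus \{1\}$ and $R \geq 0$, there are an epimorphism $\pi \colon E' \to \bar E$ and an admissible triple $(\bar E, \bar A, \bar U)$ such that:
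\begin{enumerate}
\item $\pi(Z) \subset \pi(U) = \bar U$, and in particular $\pi(E) = \bar E$;
\item $\ker \pi < \ker q'$;
\item $\bar U$ is the normal closure of $\pi(u)$ in $\bar U$;
\item $\pi(A') \subset \bar A$, and $\pi$ is injective on $\mathsf B_{A'}(R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $W$ be the normal closure of $u$ in $U$. It is subnormal in $E$, so it is suitable for $A'$ by Lemmas \ref{lem:subnormal} and \ref{lem:extend}. Let $Y$ be the union of $Z$ and a finite generating set of $U$. Apply Theorem \ref{thm:sc} to $E'$, $W$, $Y$ and $R$, and set $\bar U = \pi(U)$. Then $\pi(Z) \subset \pi(W) = \bar U$, which gives (1) and (3). Item (2) holds because $Y \cdot W \subset \ker q'$, and (4) is part of Theorem \ref{thm:sc}.

It remains to check admissibility. By (1), the finitely generated group $\bar U$ is normal in $\bar E$. Since it is suitable, it is non-trivial, and $\bar E$ has no non-trivial finite normal subgroup. An element of finite order in $\bar U$ has a preimage $e \in E'$ of finite order, and $e \in \ker q'$ by (2). Now $e$ is conjugate into $E$, hence into $E \cap \ker q' = U$. So $e = 1$, and $\bar U$ is torsion-free.
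\end{proof}

\subsection{Dehn filling}

A \emph{circuit} in a simplicial graph is an embedded cycle. The graph is \emph{fine} if, for every $n$, each edge lies in finitely many circuits of length $n$. Let $G$ be a finitely generated group and $B$ an infinite, finitely generated, proper subgroup. By a \emph{$G$-graph on $G/B$} we mean a connected $G$-invariant simplicial graph with vertex set $G/B$ and finitely many orbits of edges.

We use Bowditch's description of relative hyperbolicity \cite[Section 4]{Bow12}; see \cite{Hru10} for its equivalence with the other definitions. The group $G$ is hyperbolic relative to $B$ if and only if pairs of distinct points of $G/B$ have finite stabilizers, and some $G$-graph on $G/B$ is fine and hyperbolic. In that case every $G$-graph on $G/B$ is fine and hyperbolic.

\begin{theorem}[Dehn filling]
\label{thm:filling}
Let $G$ be hyperbolic relative to $B$. There is a finite set $F \subset B \setminus \{1\}$ with the following property. Let $M$ be a normal subgroup of $B$ disjoint from $F$, and let $\bar G$ be the quotient of $G$ by the normal closure of $M$. Then:
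\begin{enumerate}
\item $B/M$ embeds in $\bar G$, and $\bar G$ is hyperbolic relative to $B/M$;
\item every finite subgroup of $\bar G$ is conjugate into $B/M$, or is the isomorphic image of a finite subgroup of $G$.
\end{enumerate}
\end{theorem}

Item (1) is \cite[Theorem 1.1]{Osi07}; see also \cite{GM08}. For item (2), see \cite[Section 4]{GM18}. It holds because the hyperbolicity constant of the cusped space of $\bar G$ does not depend on $M$. A finite subgroup therefore has an orbit of uniformly bounded diameter, and this orbit lies either in a horoball or in a ball that lifts isometrically.

\section{Merging orbits of pairs}

From now on, a \emph{pair} is a set of two distinct points. Its stabilizer is the setwise one, unless stated otherwise.

\subsection{A tree of copies}

Let $G$ act transitively on a set $X$. Let $\{x_1,x_2\}$ and $\{y_1,y_2\}$ be pairs in different $G$-orbits, with stabilizers $S$ and $D$, and let $K < S$ be the pointwise stabilizer of $\{x_1,x_2\}$. Suppose that we are given an injective homomorphism $\varphi \colon S \to D$ for which the bijection $x_i \mapsto y_i$ is equivariant. Set
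\[
G' = \langle G, s \mid sas^{-1} = \varphi(a) \text{ for all } a \in S \rangle .
\]
The Bass--Serre tree $T$ has vertex set $G'/G$, and an edge $\gamma S$ from $\gamma G$ to $\gamma s^{-1} G$ for each $\gamma S \in G'/S$.

The induced $G'$-set $G' \times_G X$ is a disjoint union of \emph{copies} $\gamma X$ of $X$, one for each vertex of $T$. Let $X'$ be its quotient by the identifications
\[
\gamma x_i = \gamma s^{-1} y_i \qquad (\gamma \in G', \ i = 1,2).
\]
By equivariance, these depend only on the edge $e = \gamma S$. They glue the two copies adjacent to $e$ along a pair $P_e = \gamma\{x_1,x_2\}$. Since $T$ is a tree, each copy embeds in $X'$; in particular we view $X$ as a subset of $X'$. The copies containing a given point $z \in X'$ span a subtree $T_z$, whose edges are those $e$ with $z \in P_e$. The group $G'$ is transitive on $X'$, and $sx_i = y_i$.

\begin{lemma}
\label{lem:tree}
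The following hold.
\begin{enumerate}
\item For $z \in X$, the stabilizer $G'_z$ is an HNN extension of $G_z$ with one or two stable letters, over subgroups isomorphic to $K$.
\item Let $\{z,w\} \subset X'$ be a pair. If it lies in no copy, then its pointwise stabilizer is conjugate into $S$. Otherwise it lies in at most $1 + [D : \varphi(S)]$ copies, and it is a translate of a pair in $X$ outside the $G$-orbit of $\{x_1,x_2\}$.
\item Pairs in $X$ outside the $G$-orbit of $\{x_1,x_2\}$ have the same stabilizers in $G'$ as in $G$. Two of them are in the same $G'$-orbit only if they are in the same $G$-orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $G'_z$ acts on $T_z$ without inversions. It is transitive on the vertices, because $G$ is transitive on $X$, and the stabilizer of the base vertex is $G_z$. Its orbits of edges correspond to the $G'$-orbits of couples $(e,w)$ with $w \in P_e$, that is, to the $S$-orbits in $\{x_1,x_2\}$. The edge stabilizers are conjugates of $K$. This proves (1).

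If $\{z,w\}$ lies in no copy, then $T_z$ and $T_w$ are disjoint. An element fixing $z$ and $w$ fixes the bridge between these subtrees, hence an edge of $T$.

Otherwise $T_z \cap T_w$ is a subtree, whose edges are those $e$ with $P_e = \{z,w\}$. Say that a pair in the copy $\gamma X$ is of the \emph{first type} in that copy if it belongs to $\gamma G \{x_1,x_2\}$, and of the \emph{second type} if it belongs to $\gamma G\{y_1,y_2\}$. The types are mutually exclusive. The pair $P_e$ is of the first type at the origin of $e$, and of the second type at its terminus. In a given copy, a pair of the first type equals $P_e$ for exactly one adjacent edge $e$, a pair of the second type for exactly $[D:\varphi(S)]$ adjacent edges, and any other pair for none. Hence $T_z \cap T_w$ is a star, possibly reduced to a vertex. Its centre is the unique copy in which $\{z,w\}$ is a pair not of the first type. This gives (2). It also gives (3), because the centre depends $G'$-equivariantly on the pair.
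\end{proof}

\subsection{Frames}

Let $B$ be an infinite finitely generated group, with a torsion-free subgroup $U$ of index two and an involution $h$. Thus $B = U \rtimes \langle h \rangle$, and every finite subgroup of $B$ has order at most two.

\begin{definition}
A \emph{frame} over $(B,h)$ is a finitely generated group $G > B$, with an element $t \in G$, such that:
\begin{itemize}
\item[(F1)] $G$ is hyperbolic relative to $B$;
\item[(F2)] $G$ has no element of order four;
\item[(F3)] $h$, $t$ and $ht$ are conjugate in $G$.
\end{itemize}
\end{definition}

By (F3), the subgroup $V = \langle h,t \rangle$ is a Klein four-group, so $t \notin B$. In the $G$-set $X = G/B$, we write $\infty = B$ and $0 = tB$. Condition (F3) is what will make the limit Moufang set proper.

\begin{lemma}
\label{lem:frame}
There exists a frame over $(B,h)$. In any frame, $U$ acts freely on $X \setminus \{\infty\}$. The pointwise stabilizer of a pair in $X$ has order at most two, and its stabilizer is elementary abelian of order at most four. The stabilizer of $\{\infty,0\}$ is $V$.
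\end{lemma}

\begin{proof}
Identify $h$ with an involution of $\Alt(4)$, and let $t \in \Alt(4)$ be another involution. The amalgam $\Alt(4) *_{\langle h \rangle} B$ is hyperbolic relative to $B$, and its finite subgroups are conjugate into the factors. So it is a frame.

In any frame, the stabilizer in $B$ of a point other than $\infty$ is finite by (F1). It therefore meets $U$ trivially and has order at most two. The stabilizer of a pair then has order at most four, and is elementary abelian by (F2). Finally, $h$ fixes both $\infty$ and $0$, while $t$ exchanges them.
\end{proof}

\begin{proposition}
\label{prop:merge}
Let $G$ be a frame over $(B,h)$, and let $g \in G \setminus (B \cup BtB)$. There are a finitely generated group $G' > G$ and a subgroup $B < B' < G'$ such that:
\begin{enumerate}
\item $B'$ is an HNN extension of $B$ over subgroups of order at most two;
\item $G'$ is generated by $G$ and $B'$, and $g \in B'tB'$;
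\item $G'$ is hyperbolic relative to $B'$, and has no element of order four.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(x_1,x_2) = (\infty, g\infty)$ and $(y_1,y_2) = (\infty,0)$. Since $t$ exchanges $\infty$ and $0$, and $g \notin BtB$, the two pairs lie in different orbits. Define $\varphi \colon S \to V$ as follows. If $K \neq \{1\}$, send its generator to $h$. If $S \neq K$, choose an element of $S \setminus K$ and send it to $t$. By Lemma \ref{lem:frame}, this defines an injective homomorphism for which $x_i \mapsto y_i$ is equivariant.

Form $G'$ and $X'$ as above, and let $B' = G'_\infty$. Item (1) is Lemma \ref{lem:tree}(1). We have $s\infty = \infty$ and $sg\infty = t\infty$, which gives (2). Finite subgroups of $G'$ are conjugate into $G$, so $G'$ has no element of order four. By Lemma \ref{lem:tree}, every pair in $X' = G'/B'$ has finite stabilizer and lies in at most five copies. We are left to find a fine hyperbolic $G'$-graph on $X'$.

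Choose a $G$-graph $\mathcal X$ on $X$ in which both $\{x_1,x_2\}$ and $\{y_1,y_2\}$ are edges. It is fine and hyperbolic by (F1). The union $\mathcal X'$ of its $G'$-translates is a $G'$-graph on $X'$. A pair lying in two copies is of the form $P_e$, and is an edge in both. So each copy of $\mathcal X$ is a full subgraph of $\mathcal X'$.

We claim that every circuit $c$ of length $n$ in $\mathcal X'$ can be cut along chords into circuits $c_1, \dots, c_m$, each contained in a copy, whose lengths satisfy
\begin{equation}
\label{eq:cut}
\sum_{i=1}^m (n_i - 2) = n - 2 .
\end{equation}
If the subtrees $T_z$, for $z$ a vertex of $c$, have a common vertex, then $c$ lies in a copy. Otherwise two of them, say $T_z$ and $T_w$, are disjoint, by the Helly property of trees. Let $e$ be an edge of the bridge between them. Then $z,w \notin P_e$. Adjacent vertices of $\mathcal X'$ have intersecting subtrees, so every path from $z$ to $w$ meets $P_e$. Hence $P_e$ is a chord of $c$. It cuts $c$ into two shorter circuits whose lengths add up to $n+2$, and the claim follows by induction on $n$.

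Since $\mathcal X$ is hyperbolic, there are constants $C$ and $\ell$ such that every circuit of length $k$ in $\mathcal X$ is filled by at most $C(k-2)$ loops of length at most $\ell$. By \eqref{eq:cut}, the same holds in $\mathcal X'$. This is a linear isoperimetric inequality, so $\mathcal X'$ is hyperbolic \cite[III.H.2.9]{BH99}.

Finally, fix $n$ and an edge $f$ of $\mathcal X'$, and let $c$ be a circuit of length $n$ through $f$. By \eqref{eq:cut}, it is cut into at most $n-2$ pieces, each of length at most $n$. Order them so that $c_1$ contains $f$ and each later piece shares an edge with an earlier one. Every edge lies in at most five copies, and the copies are fine, so there are finitely many choices for each piece. Thus $\mathcal X'$ is fine.
\end{proof}

\section{Simple root groups}

We can now prove Theorem \ref{intro:general}, with the additional control needed in the next section.

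\begin{theorem}
\label{thm:general}
Let $(E,A,U)$ be an admissible triple, let $h \in E$ be an involution, and let $R \geq 0$. There is a subgroup $N < U$, normal in $E$, with the following properties.
\begin{itemize}
\item $U/N$ is infinite and simple.
\item The projection $E \to E/N$ is injective on $\mathsf B_A(R)$.
\item $U/N$ is a root group of a proper Moufang set. The little projective group is finitely generated and simple, the corresponding point stabilizer is $(U/N) \rtimes \langle h \rangle$, and the Hua subgroup is $\langle h \rangle$.
\end{itemize}
\end{theorem}

\begin{proof}
Increase $R$ so that $\mathsf B_A(R)$ contains a non-trivial element of $U$. Let $B_0 = U \rtimes \langle h \rangle < E$, and let $G_0$ be a frame over $(B_0,h)$. Enumerate $G_0 = \{g_1, g_2, \dots\}$ and $U = \{u_1,u_2,\dots\}$. We keep the same names for the images of these elements in quotients.

We construct an increasing sequence of subgroups $N_k < U$, normal in $E$, starting from $N_0 = \{1\}$. Write $E_k = E/N_k$, $U_k = U/N_k$ and $B_k = U_k \rtimes \langle h \rangle$. At the same time we construct frames $G_k$ over $(B_k,h)$, and epimorphisms $G_k \to G_{k+1}$ that extend $B_k \to B_{k+1}$ and send $t$ to $t$. The following conditions will hold.
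\begin{enumerate}
\item There is an admissible triple $(E_k,A_k,U_k)$, where $A_k$ contains the image of $A$, and $E \to E_k$ is injective on $\mathsf B_A(R)$.
\item If $k \geq 1$, then $g_k \in B_k \cup B_k t B_k$.
\item If $k \geq 1$, then $u_k$ is trivial in $U_k$ or normally generates $U_k$.
\end{enumerate}

\emph{The inductive step.} Suppose that stage $k$ is complete. If $g_{k+1} \in B_k \cup B_ktB_k$, let $G' = G_k$ and $B' = B_k$. Otherwise, let $G'$ and $B'$ be given by Proposition \ref{prop:merge}, applied to $g_{k+1}$. In both cases $G'$ is hyperbolic relative to $B'$. Let $F \subset B' \setminus \{1\}$ be the finite set provided by Theorem \ref{thm:filling}.

The group $B'$ is an HNN extension of $B_k$, with a possibly empty set $Z$ of stable letters. Let $E'$ be the HNN extension of $E_k$ with the same stable letters and the same defining isomorphisms. By Britton's Lemma, $B'$ is a subgroup of $E'$. The associated subgroups have order at most two, and every involution of $B_k$ lies in the coset $hU_k$. So the defining isomorphisms are compatible with the projection $E_k \to E_k/U_k$, and we are in case (b) of Proposition \ref{prop:absorb}.

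Let $u = u_{k+1}$ if this element is non-trivial in $U_k$, and let $u$ be any non-trivial element of $U_k$ otherwise. Apply Proposition \ref{prop:absorb} to $u$, with a radius $R' \geq R$ such that $F \subset \mathsf B_{A'}(R')$. We obtain $\pi \colon E' \to E_{k+1}$ and an admissible triple $(E_{k+1},A_{k+1},U_{k+1})$. The restriction of $\pi$ to $E_k$ is surjective, and its kernel lies in $U_k$. This defines $N_{k+1}$, and conditions (1) and (3) hold. Moreover, since $\pi(Z) \subset U_{k+1}$,
\begin{equation}
\label{eq:onto}
\pi(B') = \pi(B_k) = B_{k+1}.
\end{equation}

The subgroup $M = B' \cap \ker \pi$ is normal in $B'$ and disjoint from $F$. Let $G_{k+1}$ be the quotient of $G'$ by the normal closure of $M$. By Theorem \ref{thm:filling}, it contains $B'/M = B_{k+1}$ and is hyperbolic relative to it. It has no element of order four, since neither $G'$ nor $B_{k+1}$ has one. Condition (F3) passes to quotients, so $G_{k+1}$ is a frame over $(B_{k+1},h)$. As $G'$ is generated by $G_k$ and $B'$, equation \eqref{eq:onto} shows that $G_k \to G_{k+1}$ is surjective. Condition (2) holds in $G'$, hence in $G_{k+1}$. This completes the step.

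\medskip

\emph{The limit.} Let $N = \bigcup_k N_k$, and let $G$ be the direct limit of the groups $G_k$. It is a quotient of $G_0$, so it is finitely generated. It contains the direct limit of the $B_k$, which is $\hat B = \hat U \rtimes \langle h \rangle$, where $\hat U = U/N$. By (1), the projection $E \to E/N$ is injective on $\mathsf B_A(R)$, and so $\hat U \neq \{1\}$. The group $\hat U$ is a direct limit of torsion-free groups, hence infinite. It is simple by (3).

The elements $h$, $t$ and $ht$ are conjugate involutions of $G$. As before, this gives $t \notin \hat B$. It also shows that
\begin{equation}
\label{eq:parity}
\text{every homomorphism } G \to \mathbb Z/2\mathbb Z \text{ vanishes on } h,
\end{equation}
since $h$, $t$ and $ht$ must have the same image.

Let $X = G/\hat B$, with $\infty = \hat B$ and $0 = t\hat B$. By (2), and because $h$ commutes with $t$, we have $G \setminus \hat B = \hat B t \hat B = \hat U t \hat B$. So $\hat U$ is transitive on $X \setminus \{\infty\}$. Suppose that $v \in \hat U$ fixes a point $g\infty \neq \infty$. Lift $v$, $g$ and $b = g^{-1}vg \in \hat B$ to $U$, $G_0$ and $B_0$. The equality $g^{-1}vg = b$ holds in some $G_k$, and $g \notin B_k$. By Lemma \ref{lem:frame}, $v = 1$. Therefore $\hat U$ is sharply transitive on $X \setminus \{\infty\}$.

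It follows that the pointwise stabilizer of $\{\infty,0\}$ in $G$ is $\langle h \rangle$. The element $h$ acts non-trivially on $X$, being conjugate to $t$, so the action of $G$ is faithful. Since $\hat U$ is normal in $\hat B$, the groups $U_{g\infty} = g\hat Ug^{-1}$ are well defined, and they make $X$ a Moufang set.

The little projective group $G^\dagger$ is the normal closure of $\hat U$ in $G$. It is transitive, so $G = G^\dagger \hat B = G^\dagger \langle h \rangle$. By \eqref{eq:parity}, we have $G^\dagger = G$. Hence the Hua subgroup is $\langle h \rangle$, and the Moufang set is proper.

Finally, let $J \neq \{1\}$ be a normal subgroup of $G$. The action is faithful and doubly transitive, so $J$ is transitive and $G = J\hat B$. If $J \cap \hat B$ were trivial, then $G/J \cong \hat B$ would map onto $\hat B/\hat U$, contradicting \eqref{eq:parity}. Suppose that $J \cap \hat U = \{1\}$. Then $J \cap \hat B$ has order two, and $\hat B = \hat U \times (J \cap \hat B)$. So $h$ is the only involution of $\hat B$, and is central in $\hat B$. It then fixes every point of $\hat U \cdot 0 = X \setminus \{\infty\}$, which is impossible. Therefore $J$ meets the simple group $\hat U$ non-trivially, and so contains it. We conclude that $J = G^\dagger = G$.
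\end{proof}

\section{Universality and Property (T)}

We first show that the root groups can be made to contain any countable torsion-free group, following \cite[Section 4]{CFF}.

\begin{theorem}
\label{thm:SQ}
Let $(E,A,U)$ be an admissible triple, let $h \in E$ be an involution, and let $L$ be a countable torsion-free group. There is a subgroup $N < U$, normal in $E$, such that $U/N$ is infinite, simple, contains $L$, and is a root group of a proper Moufang set with finitely generated simple little projective group. The corresponding point stabilizer is $(U/N) \rtimes \langle h \rangle$.
\end{theorem}

\begin{proof}
By \cite[Theorem IV.3.1]{LS01}, we may assume that $L$ is finitely generated. Apply Proposition \ref{prop:absorb} to $E * L$, with $R = 1$. This gives an admissible triple $(\bar E,\bar A,\bar U)$, where $\bar E$ is the quotient of $E$ by a subgroup of $U$. In particular, the image of $h$ is an involution. The group $L$ embeds in $\bar U$, and its image lies in $\mathsf B_{\bar A}(1)$. Now apply Theorem \ref{thm:general} to this triple, with $R = 1$.
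\end{proof}

\begin{corollary}
\label{cor:char}
Let $n \geq 2$ and let $L$ be a countable torsion-free group. There is a proper Moufang set, with finitely generated simple little projective group, whose root groups are infinite simple characteristic quotients of $F_n$ that contain $L$.
\end{corollary}

\begin{proof}
Let $E = \Aut(F_n)$, which is acylindrically hyperbolic \cite{GH21}, and let $U = \Inn(F_n) \cong F_n$. A finite normal subgroup of $E$ meets $U$ trivially, so it centralizes $U$ and is trivial. Let $h$ be the automorphism that inverts one element of a basis and fixes the others. Theorem \ref{thm:SQ} applies. A subgroup of $\Inn(F_n)$ that is normal in $\Aut(F_n)$ corresponds to a characteristic subgroup of $F_n$.
\end{proof}

This proves Theorem \ref{intro:char}. Varying $L$ gives Theorem \ref{intro:main}:

\begin{corollary}
\label{cor:continuum}
There are continuum many proper Moufang sets, with finitely generated simple little projective groups, whose root groups are $2$-generated, infinite, simple, and pairwise non-isomorphic.
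\end{corollary}

\begin{proof}
Take $n = 2$ in Corollary \ref{cor:char}. There are continuum many isomorphism types of finitely generated torsion-free groups $L$ \cite{Cam53}, and only countably many of them embed in any one countable group.
\end{proof}

\begin{corollary}
\label{cor:T}
Every finitely generated, torsion-free, acylindrically hyperbolic group $\Gamma$ has an infinite simple quotient that is a root group of a proper Moufang set, with simple little projective group $G$. If $\Gamma$ has Property (T), then so do the root groups and $G$.
\end{corollary}

\begin{proof}
Let $P = \Gamma * \langle h \rangle$, where $h$ has order two, and let $q \colon P \to \langle h \rangle$ be the retraction. By Lemma \ref{lem:extend}, $\Gamma$ is suitable for some acylindrical generating set of $P$. Let $\Sigma$ be a finite generating set of $\Gamma$. Apply Theorem \ref{thm:sc} with $W = \Gamma$ and $Y = h\Sigma h$, to obtain $\pi \colon P \to E$.

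The subgroup $U = \pi(\Gamma)$ is suitable. It is normalized by $\pi(h)$, hence normal in $E$. We have $\ker \pi < \ker q$, so $\pi(h)$ is an involution. Since $\ker q$ is torsion-free, so is $U$, by Theorem \ref{thm:sc}(3). Thus $E$ and $U$ belong to an admissible triple, and Theorem \ref{thm:general} gives the Moufang set.

If $\Gamma$ has Property (T), then so do the root group $\hat U$ and its finite extension $\hat B$. In an affine isometric action of $G$ on a Hilbert space, $\hat B$ therefore fixes a vector $\xi$. Since $G = \hat B \cup \hat B t \hat B$, every element of $G$ moves $\xi$ by at most $\|t\xi - \xi\|$. So $G$ has a bounded orbit, hence a fixed point, and $G$ has Property (T) \cite[Chapter 2]{BHV08}.
\end{proof}

Taking for $\Gamma$ a torsion-free uniform lattice in $\mathrm{Sp}(2,1)$, we obtain Theorem \ref{intro:T}.

\section{Other Hua subgroups}

Theorem \ref{thm:general} relies on the fact that a group of order two has no non-trivial automorphism. This is why the map $B \to B/U$ always extends to the HNN extension $B'$. For larger Hua subgroups, we avoid the issue by merging only pairs with trivial pointwise stabilizer.

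\begin{theorem}
\label{thm:hua}
Let $H$ be a countable group without involutions. There is a Moufang set whose Hua subgroup is $H$ and whose root groups are non-abelian free groups.
\end{theorem}

\begin{proof}
Let $D = H \times \langle t \rangle$, where $t$ has order two. We consider countable groups $G > D$, acting transitively on a set $X$ with distinct points $\infty$ and $0 = t\infty$, such that the following hold.
\begin{enumerate}
\item The stabilizer of $\{\infty,0\}$ is $D$, and its pointwise stabilizer is $H$.
\item Every pair outside the orbit of $\{\infty,0\}$ has trivial pointwise stabilizer.
\item $B = G_\infty$ is the free product of $H$ and a free group.
\end{enumerate}
Each of them will come with a retraction $\rho \colon B \to H$. We start from $G = D * \langle f \rangle$, where $f$ has infinite order, acting on $G/H$, with $\rho$ the identity. The pairs $p_n = \{\infty, f^n\infty\}$, for $n \geq 1$, have trivial stabilizers. They lie in distinct orbits, none of which contains $\{\infty,0\}$.

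Let $\{x_1,x_2\}$ be a pair outside the orbit of $\{\infty,0\}$. By (2), its stabilizer $S$ has order at most two and $K = \{1\}$. Let $\varphi$ be the embedding of $S$ in $\langle t \rangle$, let $(y_1,y_2) = (\infty,0)$, and form $G'$ and $X'$. By Lemma \ref{lem:tree}(1), the group $B' = G'_\infty$ is the free product of $B$ and a free group of rank one or two. So (3) holds for $G'$, and $\rho$ can be extended with arbitrary values on the new free generators. Since $B'$ has no involutions, Lemma \ref{lem:tree}(2) shows that a pair lying in no copy has trivial pointwise stabilizer. Conditions (1) and (2) for $G'$ now follow from Lemma \ref{lem:tree}(3).

Iterate this step, in such an order that every pair in the union of the sets $X$ eventually joins the orbit of $\{\infty,0\}$. By Lemma \ref{lem:tree}(3), each $p_n$ keeps a trivial stabilizer, and stays in an orbit distinct from those of $\{\infty,0\}$ and of the other $p_m$, until the step that treats its own orbit. At that step take $(x_1,x_2) = (\infty,f^n\infty)$. The two orbits of edges of $T_\infty$ are represented by the edge from $G$ to $s^{-1}G$ and its translate by $f^{-n}$. So we may take $s$ and $tsf^n$ as the new free generators of $B'$. Set
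\[
\rho(s) = 1, \qquad \rho(tsf^n) = c_n,
\]
where $c_1 = c_2 = 1$, and $c_3, c_4, \dots$ runs through $H$.

Now let $G$, $X$, $B$ and $\rho$ denote the unions, and let $U = \ker \rho$. The action is doubly transitive, the pointwise stabilizer of $\{\infty,0\}$ is $H$, and $B = U \rtimes H$. Hence $U$ is sharply transitive on $X \setminus \{\infty\}$. The action is faithful, because $H$ contains no non-trivial normal subgroup of the free product $B$. So the conjugates of $U$ make $X$ a Moufang set. The group $U$ is free by the Kurosh Subgroup Theorem, and it is non-abelian because $B$ has infinitely many free generators.

In $G/G^\dagger$ we have $tf^n = c_n$ for all $n \geq 1$. The cases $n = 1,2$ give $f = t = 1$, and the remaining ones show that $H < G^\dagger$. Thus the Hua subgroup is $H$.
\end{proof}

\section{Outlook}

Our constructions leave the third part of the root groups conjecture untouched. Being special is a condition on every triple of points, so merging two orbits of pairs would impose one new relation for each new triangle. The resulting group would no longer be an HNN extension.

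\begin{question}
Is there a special Moufang set with non-abelian root groups?
\end{question}

The little projective groups of Theorem \ref{thm:general} are not finitely presentable. Otherwise the sequence $G_k$ would stabilize, and the simple group $U/N$ would coincide with an acylindrically hyperbolic group $U_k$.

\begin{question}
Is there an infinite proper Moufang set whose little projective group is finitely presentable?
\end{question}

\end{document}
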